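\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\PD}{PD}
\newcommand{\lBD}{\underline{\operatorname{BD}}}
\newcommand{\uBD}{\overline{\operatorname{BD}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Hausdorff and packing dimensions of a Julia set]{A quadratic Julia set whose Hausdorff and packing dimensions differ}
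\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are quadratic polynomials whose Julia set has Hausdorff dimension strictly smaller than its packing dimension, and has no box dimension.
The examples have a Siegel disk of bounded type.
The proof rests on an estimate of the Poincar\'e series at all scales around the critical point.
\end{abstract}

\maketitle

\section{Introduction}
Let~$f$ be a rational map of degree at least~$2$.
The size of its Julia set~$J(f)$ can be measured by the Hausdorff dimension, the lower and upper box (or Minkowski) dimensions, and the packing dimension.
These satisfy
\begin{equation}\label{e:dimensions}
\HD(J(f)) \le \lBD(J(f)) \le \uBD(J(f)) = \PD(J(f)),
\end{equation}
where the equality holds because every relatively open piece of~$J(f)$ is mapped onto~$J(f)$ by an iterate, see~\cite[Corollary~3.9]{Fal}.

The four numbers coincide for hyperbolic maps~\cite{Sul83}, and under various weak hyperbolicity assumptions~\cite{Prz98,GS09,RLS14}; see~\cite{AL08} for Feigenbaum maps.
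The proofs compare them with the hyperbolic dimension, by means of the conformal measure of minimal exponent or of the \emph{Poincar\'e series}
$$ \cP(z,t) := \sum_{k=0}^\infty \sum_{w \in f^{-k}(z)} |Df^k(w)|^{-t}. $$
The study of this series at the critical point by Rivera-Letelier and Shen~\cite{RLS12} belongs to this line of work.
Avila and Lyubich showed that the hyperbolic dimension can be smaller than the Hausdorff dimension~\cite{AL22}, but their Julia sets have positive area, so all the numbers in~\eqref{e:dimensions} equal~$2$.
The four dimensions agree for the limit set of every finitely generated Kleinian group~\cite{Bis96,BJ97}, and they can differ for transcendental entire functions~\cite{Sta00,RS05}.
As far as we know, it has remained open whether they agree for every rational map.
We show that they do not.

\begin{theoalph}\label{t:main}
There is a quadratic polynomial~$f$, with a Siegel disk of bounded type, such that
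$$ \HD(J(f)) \le \lBD(J(f)) < \uBD(J(f)) = \PD(J(f)) < 2. $$
\end{theoalph}

These Julia sets are locally connected~\cite{Pet96} and porous~\cite{McM98}.
To describe the examples, let~$f_\theta(z) = z^2 + v$ be the quadratic polynomial having a fixed point of multiplier~$e^{2\pi i\theta}$, and let~$\varphi$ be the golden ratio~$(1+\sqrt5)/2$.

\begin{definition}
Given an integer~$L \ge 1$, put~$A := \lceil \exp(\varphi^L) \rceil$.
Denote by~$\Theta_L$ the Cantor set of continued fractions~$\theta = [0;a_1,a_2,\ldots]$ such that each~$a_i$ is~$1$ or~$A$, and each occurrence of~$A$ is immediately preceded by at least~$L$ occurrences of~$1$.
\end{definition}

\begin{theoalph}\label{t:reduced}
There are constants~$c, C > 0$ such that for every sufficiently large~$L$, and every~$\theta$ in~$\Theta_L$, the following properties hold.
\begin{enumerate}
\item[1.] If~$a_i = 1$ for all large~$i$, then~$\uBD(J(f_\theta)) \le 2 - cL/\log A$.
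\item[2.] If~$(a_i)$ is eventually periodic, with period formed by~$L$ ones followed by~$A$, then~$\lBD(J(f_\theta)) \ge 2 - C/\log A$.
\end{enumerate}
\end{theoalph}

Both kinds of rotation numbers are dense in~$\Theta_L$.
So, for large~$L$, the box dimensions are discontinuous at every point of~$\Theta_L$, although the Julia set moves continuously.
We show that Theorem~\ref{t:main} holds for a residual set of~$\theta$ in~$\Theta_L$, and that on this set the ratio~$(2 - \HD)/(2 - \PD)$ is at least a constant times~$L$.

\subsection{Strategy and organization}
We follow an orbit through its visits to a sector based at the critical point.
Each visit has a level, which records its scale.
At every visit a definite proportion of the area falls into the Siegel disk, and from one visit to the next the level decreases at most by a constant.
A partial quotient~$A$ opens long fjords in the Siegel disk.
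We have chosen~$A$ so that, seen from~$L$ levels above, these fjords fill a definite proportion of the area.
An orbit falling into one of them descends about~$L$ levels at once, and its derivative gains a power of~$A$.
In the situation of part~2 this can be repeated indefinitely, at the cost of a bounded factor in area each time.
In the situation of part~1 the orbit must eventually climb back before it can fall again, so each power of~$A$ costs a factor~$e^{-cL}$.

The uniformity in~$A$ comes from two theorems, of Dudko and Lyubich~\cite{DL22} and of Dudko and Lim~\cite{DLim26}.
They are stated in~\S\ref{s:preliminaries}, where we also deduce Theorem~\ref{t:main} from Theorem~\ref{t:reduced}.
In~\S\ref{s:geometry} we convert them into area estimates, and in~\S\ref{s:excursions} we study the passage from one visit to the next.
Parts~1 and~2 of Theorem~\ref{t:reduced} are proved in~\S\ref{s:upper} and~\S\ref{s:lower}.

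Several ideas are borrowed.
The drift of orbits towards deep renormalization levels is the mechanism of~\cite{AL08,AL22}, and a long run of small partial quotients followed by a huge one is the perturbation of~\cite{BC12}.
The picture of fjords is that of~\cite{DL22}, and the use of the hyperbolic metric outside the Siegel disk follows~\cite{McM98}.
That a large partial quotient spoils the conformal welding only on a small set is an idea of~\cite{PZ04}.
We sum the Poincar\'e series along a discrete sequence of scales at the critical point as in~\cite{RLS12}, and we pass from it to the box dimension as in~\cite{Bis96}.

\section{Preliminaries}\label{s:preliminaries}
From now on~$L$ is larger than an absolute constant, $\theta$ is in~$\Theta_L$, and
$$ f := f_\theta, \qquad J := J(f), \qquad M := (\log A)/L. $$
The constants~$c, C > 0$ and~$\lambda \in (0,1)$, and those implicit in~$\lesssim$, $\asymp$, $O(\cdot)$ and in the words ``bounded'' and ``definite'', are independent of~$L$ and~$\theta$.
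They may change from line to line.
A constant that may depend on~$\theta$ is denoted by~$C_\theta$.

\subsection{Siegel disks of bounded type}
The following is classical, see~\cite{Dou87} and~\cite{McM98}.

\begin{fact}\label{f:classical}
The map~$f$ has a Siegel disk~$Z$, bounded by a quasicircle through the critical point~$0$ whose constant depends only on~$A$.
Every point outside~$J$ either escapes or is eventually mapped into~$Z$.
The set~$J$ is porous, so~$\uBD(J) < 2$ and~$\area(J) = 0$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{t:main} assuming Theorem~\ref{t:reduced}]
By Fact~\ref{f:classical}, the linearizing maps from the closed unit disk onto~$\overline{Z}$ that send~$1$ to~$0$ form a precompact family as~$\theta$ ranges over~$\Theta_L$.
A limit of such maps linearizes the limit polynomial and has the critical point on the boundary of its image.
So the linearizing map depends continuously on~$\theta$, and the condition~$z \notin J(f_\theta)$ is open in~$(\theta,z)$.
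Since repelling cycles persist, $J(f_\theta)$ is continuous on~$\Theta_L$ for the Hausdorff metric.
Hence the area~$a(\theta,r)$ of its $r$-neighborhood is continuous in~$\theta$.

With the constants of Theorem~\ref{t:reduced}, put~$\alpha := cL/(2\log A)$ and~$\beta := 2C/\log A$, and take~$L$ so large that~$\alpha > \beta$.
For each integer~$k \ge 1$, the set of~$\theta$ such that~$a(\theta,r) < r^\alpha$ for some~$r < 1/k$ is open, and it is dense by part~1.
The set of~$\theta$ such that~$a(\theta,r) > r^\beta$ for some~$r < 1/k$ is open, and it is dense by part~2.
On the intersection of all these sets we have~$\lBD(J) \le 2 - \alpha$ and~$\uBD(J) \ge 2 - \beta$.
This intersection is residual, so the theorem follows from~\eqref{e:dimensions} and Fact~\ref{f:classical}.
\end{proof}

\subsection{Coordinates}
Put
$$ Z' := -Z, \quad \Omega := \C \setminus \overline{Z}, \quad \Omega' := f^{-1}(\Omega) = \Omega \setminus \overline{Z'}, \quad \Omega_0 := \Omega \cap B(0,3). $$
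We have~$f^{-1}(\Omega_0) \subset \Omega_0$, $Z \subset B(0,2)$, and~$\diam(Z) \ge 1/4$.
Identify~$\partial Z$ with~$\T := \R/\mathbb{Z}$ so that the critical point is~$0$ and~$f$ is~$x \mapsto x + \theta$.
The \emph{length}~$|I|$ of an arc, and the notation~$|x - x'|$, refer to~$\T$.
The linearizing map extends this identification to an \emph{internal coordinate}~$\nu$ on~$Z$, with values in the upper half-plane~$\HH$ modulo~$1$.

Let~$\Phi$ be the Riemann map from the exterior of the unit disk onto~$\Omega$ with~$\Phi(1) = 0$.
Write~$z = \Phi(e^{2\pi(\eta + i\xi)})$, with~$|\xi| \le 1/2$ unless we lift to~$\HH$.
We call~$\zeta := \xi + i\eta$ the \emph{external coordinate} of~$z$, $\eta = \eta(z)$ its \emph{height}, and~$x(z) := \Phi(e^{2\pi i \xi}) \in \T$ its \emph{foot}.
Let~$\gamma$ be the ray~$\xi = 0$.
Denote by~$\omega_z$ the harmonic measure of~$\Omega \cup \{\infty\}$ at~$z$.
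Then~$\omega := \omega_\infty$ is Lebesgue measure in the coordinate~$\xi$.
The maximum principle gives~$|z| \le 2e^{2\pi\eta(z)}$ and, for~$w$ in~$\Omega'$ and~$X \subset \T$,
\begin{equation}\label{e:harmonic}
\eta(f(w)) \le 2\eta(w), \qquad \omega_{f(w)}(X + \theta) \le \omega_w(X) + \omega_{-w}(X).
\end{equation}

Let~$d$ be the hyperbolic distance of~$\Omega$.
The hyperbolic metric is~$|d\zeta|/\eta$, and at bounded heights it is comparable to~$|dz|/\dist(z,Z)$.
For~$w$ in~$f^{-k}(\Omega)$, denote by~$\delta_k(w) \le 1$ the reciprocal of the hyperbolic norm of~$Df^k(w)$.
Since~$f \colon \Omega' \to \Omega$ is a covering, comparison with a punctured disk gives
\begin{equation}\label{e:contraction}
\delta_1(w) \le 1 - c\, e^{-2 d(w,Z')}.
\end{equation}
In the external coordinate, each inverse branch of~$f^k$ lifts to a univalent map~$G \colon \HH \to \HH$.
By the Koebe distortion theorem, $\delta_k$ changes by a bounded factor when the branch is continued along a path of bounded hyperbolic length.
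Suppose~$I$ is an open arc such that none of~$I, I + \theta, \ldots, I + (k-1)\theta$ contains~$0$.
Then the branch sending~$I + k\theta$ to~$I$ extends by reflection to a univalent map from~$\C_{I + k\theta}$ into~$\C_I$, where~$\C_I := \C \setminus (\R \setminus I)$ and~$I$ is read in the coordinate~$\xi$.
We call it the \emph{branch along~$I$}.

\subsection{Real bounds}
Let~$p_n/q_n$ be the convergents of~$\theta$ and put~$\ell_n := |q_n\theta - p_n|$, so that~$\ell_n = a_{n+2}\ell_{n+1} + \ell_{n+2}$.
An integer~$m$ is a \emph{gate} if~$a_{m+2} = A$.
Gates are at least~$L - 1$, and more than~$L$ apart.
If~$[n,n')$ contains no gate, then~$\ell_n/\ell_{n'} \asymp \varphi^{n'-n}$.
So for gates~$m < m'$ we have
\begin{equation}\label{e:brjuno}
\ell_m \asymp A\, \ell_{m+1} \qquad \text{and} \qquad \ell_{m'} \log A \lesssim \ell_{m+1}.
\end{equation}
The \emph{tips} of a gate~$m$ are the points~$-j\theta$ with~$0 \le j < q_{m+1}$.
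They cut~$\T$ into \emph{tiles}, of length~$\ell_m$ or~$\ell_m + \ell_{m+1}$.
Let~$p(x)$ be a tip nearest to~$x$, and put
$$ \kappa_m(x) := 1 + |x - p(x)|/\ell_{m+1}, \qquad \rho_n(x) := \omega([x - \ell_n, x + \ell_n]), $$
where the last arc is all of~$\T$ if~$2\ell_n \ge 1$.

The following two results hold, with an absolute constant~$K$, for every rotation number of bounded type.

\begin{fact}[{\cite[Theorem~1.1]{DL22}}]\label{f:DL}
Let~$I$ be an arc of length~$\ell_n$, and let~$3I$ be its union with the two adjacent arcs of the same length.
The curves in~$\Omega \cup \{\infty\}$ joining~$I$ to~$\T \setminus 3I$ have extremal width at most~$K$.
\end{fact}

\begin{fact}[{\cite[Pseudo-Bubble Bounds, part~(2b)]{DLim26}}]\label{f:angle}
Every point of~$Z'$ is at hyperbolic distance at most~$K$ from~$\gamma$.
\end{fact}

Fact~\ref{f:angle} is the case of the bubble of generation~$0$ in the cited theorem.
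It says that~$|\xi| \lesssim \eta$ on~$Z'$.
By symmetry, $\partial Z'$ has harmonic measure~$1/2$ at~$\infty$ in~$\Omega'$, so~$\partial Z'$ contains a curve from~$0$ to a definite height.

Real bounds in the external coordinate are also established in~\cite{DLim26}.
We derive the form we need from the facts above.

\begin{lem}\label{l:real}
Adjacent arcs of length~$\ell_n$ have comparable measures for~$\omega$.
For each gate~$m$ and each~$x$ in~$\T$ we have~$\rho_{m+1}(x) \asymp \rho_m(x)/\kappa_m(x)^2$.
\end{lem}

We record some consequences before the proof.
Let~$\omega[x,x']$ be the smaller of the measures of the two arcs joining~$x$ and~$x'$.
The first assertion implies
\begin{equation}\label{e:rho}
\rho_n(x') \lesssim \rho_n(x) + \omega[x,x'], \qquad \rho_{n+k}(x) \lesssim \lambda^k \rho_n(x).
\end{equation}
It also implies~$\rho_n(x') \asymp \rho_n(x)$ when~$|x - x'| \lesssim \ell_n$, and~$\rho_{n+1}(x) \asymp \rho_n(x)$ when~$n$ is not a gate.
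The second assertion gives~$\rho_{n+1}(0) \asymp \rho_n(0)$ for all~$n$.
For a tile~$I$, let~$g_I$ be the coordinate~$\xi$ of its midpoint in~$\T$.
Then, for~$1 \le \kappa \le A/10$,
\begin{equation}\label{e:tile}
\{ x \in I : \kappa_m(x) \ge \kappa \} \text{ extends a distance } \asymp \omega(I)/\kappa \text{ on each side of } g_I.
\end{equation}

\begin{proof}
By~\eqref{e:harmonic} we have~$\omega(X + \theta) \le 2\omega(X)$.
A bounded number of consecutive iterates of an arc of length~$\ell_3$ cover~$\T$, so such an arc has definite measure.
This proves the first assertion for~$n \le 3$.
For~$n > 3$ it shows that~$\omega(\T \setminus 3I) \gtrsim 1$.
So, if an arc of length~$\ell_n$ adjacent to~$I$ had much smaller measure than~$I$, the width in Fact~\ref{f:DL} would be large.

To prove the second assertion, put~$q := q_{m+1}$ and~$Q(x) := \rho_m(x)/\rho_{m+1}(x)$.
Assume~$q\theta = \ell_{m+1}$ in~$\T$; the other case is symmetric.

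We first show that~$Q(0)$ is bounded.
Let~$G$ be the branch of~$f^{-q}$ along~$(0,\ell_m)$.
It is real on an interval~$(b, b + X)$ with~$b \asymp \rho_{m+1}(0)$ and~$X \asymp \rho_m(0)$, and there it satisfies~$0 < G(\xi) < \xi$.
If~$X/b$ is large, the first assertion gives~$G(b + X/2) \ge cX$.
The curves in~$\HH$ from~$[b,2b]$ to~$[b + X/2, b + X]$ have extremal length~$\frac{1}{\pi}\log(X/b) + O(1)$.
Their images by~$G$ start to the right of~$Z'$ and avoid it.
So by Fact~\ref{f:angle} they cross a sector~$\{2b < |\zeta| < cX,\ 0 < \arg\zeta < \alpha\}$, with an absolute~$\alpha < \pi$.
Hence~$\frac{1}{\alpha}\log(X/b) \le \frac{1}{\pi}\log(X/b) + O(1)$, and~$Q(0) \lesssim 1$.

By Fact~\ref{f:angle} again, the arcs~$[0,\ell_{m+1}]$ and~$[\ell_m,2\ell_m]$ are therefore joined, inside a sector disjoint from~$Z'$, by a family of curves of bounded extremal length.
Applying~$f$ we get~$Q(\theta) \lesssim 1$.
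The tip~$p_* := \theta - q\theta$ is at distance~$\ell_{m+1}$ from~$\theta$, so~$Q(p_*) \lesssim 1$.
Every tip~$p$ is~$p_* + j\theta$ for some~$0 \le j < q$.
The Koebe distortion and one-quarter theorems, applied to the branch of~$f^{-j}$ along~$(p_* - \ell_m, p_* + \ell_m)$, give~$Q(p) \lesssim Q(p_*) \lesssim 1$.

Finally, consider~$f^q$ in the coordinate~$\xi$ on the interior of a tile.
Its inverse is a univalent map of~$\HH$ into itself that is not M\"obius, so~$f^q$ has negative Schwarzian derivative.
We use Yoccoz's lemma~\cite[Lemma~4.1]{dFdM99}: if a diffeomorphism with negative Schwarzian derivative maps each of the consecutive intervals~$J_1, \ldots, J_a$ onto the next, and~$J_1$ and~$J_a$ are comparable in size to the union, then the relative size of~$J_k$ is comparable to~$\min\{k, a + 1 - k\}^{-2}$.
The bound on~$Q$ at the tips shows that it applies to consecutive arcs of length~$\ell_{m+1}$ filling the tile up to two such arcs at each end.
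This gives the second assertion.
\end{proof}

\section{Euclidean geometry at the critical point}\label{s:geometry}
The \emph{level}~$\lev(z)$ of a point~$z$ of~$\Omega$ is the least~$n \ge 0$ such that~$\rho_n(x(z)) \le \eta(z)$.
By~\eqref{e:rho}, the levels of points at bounded hyperbolic distance differ by~$O(1)$.
Let~$e_n$ be the point of~$\gamma$ of height~$\rho_n(0)$, and put~$r_n := \dist(e_n,Z)$.
Each~$e_n$ is at bounded hyperbolic distance from~$e_{n+1}$ and from~$\partial Z'$.
This section is devoted to the following estimates.

\begin{prop}\label{p:geometry}
For every~$n \ge 0$ the following properties hold.
\begin{enumerate}
\item[1.] We have~$|e_n| \asymp r_n \asymp r_{n+1}$ and~$r_{n+k} \lesssim \lambda^k r_n$.
\item[2.] We have~$\area(Z \cap B(0,Cr_n)) \gtrsim r_n^2$.
\item[3.] Let~$z$ in~$\Omega$ satisfy~$|z| \lesssim r_n$, and put~$k := \lev(z)$.
Then~$|\zeta| \lesssim \rho_n(0)$ and~$k \ge n - O(1)$.
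If no gate exceeds~$n_*$, then
$$ d(z,e_n) \lesssim |k - n| + M \bigl( 1 + (\min\{k,n_*\} - n)_+ \bigr). $$
\item[4.] Let~$m$ be the first gate with~$m \ge n$.
Suppose~$n \ge L$, and that~$y := \ell_n/\ell_m$ is between~$(\log A)/100$ and~$(\log A)/10$.
Let~$F$ be the union, over the tiles~$I$ of~$m$, of the sectors
$$ S_I := \bigl\{ e^{-3y}\omega(I) \le |\zeta - g_I| \le e^{-y/2}\omega(I), \ \ \eta \ge |\zeta - g_I|/2 \bigr\}. $$
Then~$\area(F \cap B(0,Cr_n)) \gtrsim r_n^2$.
\end{enumerate}
\end{prop}

The proof uses a test function of bounded Dirichlet energy.
Given~$n$, let~$m$ be the first gate with~$m \ge n$, and put~$s := \ell_n$ and~$y := \ell_n/\ell_m$, with~$y := \infty$ if there is no such gate.
Fix large absolute constants~$n_0$ and~$y_0$, and call~$n$ \emph{admissible} if~$n \ge n_0$ and~$y \ge y_0$.
Every~$n \ge n_0$ exceeds some admissible integer by~$O(1)$.
Let~$\chi$ be the continuous function equal to~$1$ on~$[0,1]$, to~$0$ on~$[2,\infty)$, and affine in between.
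For an admissible~$n$, define a continuous function on~$\T$ by
$$ u(x) := \begin{cases}
\chi(|p(x)|/s)\, \chi(\log\kappa_m(x)/y) & \text{if } y \le (\log A)/10 \quad \text{(Case I)}; \\
\chi(|x|/s) & \text{otherwise} \quad \text{(Case II)}.
\end{cases} $$

\begin{lem}\label{l:energy}
The harmonic extension of~$u$ to~$\Omega \cup \{\infty\}$ has bounded Dirichlet energy.
\end{lem}

\begin{proof}
By Douglas' formula, the energy is comparable to~$\iint |u(x) - u(x')|^2 \, d\cL$, where~$d\cL := d\omega(x)\, d\omega(x')/\omega[x,x']^2$.
For consecutive short arcs~$J_1, J_0, J_2$ we have
\begin{equation}\label{e:liouville}
\cL(J_1 \times J_2) \le \log \bigl( 1 + \min\{\omega(J_1),\omega(J_2)\}/\omega(J_0) \bigr).
\end{equation}
Suppose~$|J_1| = |J_2| = h/4$ and~$h/2 \le |J_0| \le 2h$, and let~$k$ be such that~$\ell_{k+1} < h/2 \le \ell_k$.
If~$k$ is not a gate, then~\eqref{e:liouville} is bounded by Lemma~\ref{l:real}.
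The same holds if~$k$ is a gate and~$h \le \ell_k/100$.
Indeed, either~$J_0$ contains a tip, or~$J_0$ lies between the nearest tip and one of~$J_1, J_2$, and in both cases Lemma~\ref{l:real} bounds the minimum by~$C\omega(J_0)$.
In the remaining case~\eqref{e:liouville} is~$O(\log A)$.
Summing over dyadic~$h$, we get for each short arc~$T$
\begin{equation}\label{e:lipschitz}
\iint_{T \times T} |x - x'|^2 \, d\cL \lesssim |T|^2 + |T| \sum_{k \text{ gate},\ \ell_k \le 100|T|} \ell_k \log A.
\end{equation}

The function~$u$ is supported in~$[-3s,3s]$.
By Lemma~\ref{l:real}, the pairs having a point outside~$[-4s,4s]$ contribute~$O(1)$.
In Case~II the remaining pairs contribute~$O(1)$ by~\eqref{e:lipschitz}, because~$\ell_m \log A < 10s$.

In Case~I, cut each tile into \emph{blocks} at the points where~$\log\kappa_m$ is an integer in~$[1, 2y+3]$.
The \emph{depth} of a block is the least value of~$\log\kappa_m$ on it.
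A block of depth~$i$ in a tile~$I$ has measure~$\asymp e^{-i}\omega(I)$.
Only~$O(y)$ tiles meet~$[-4s,4s]$, and~$u$ vanishes on the central block of each tile and on its two neighbors.
For points in blocks of depths~$i$ and~$i'$,
$$ |u(x) - u(x')| \lesssim |p(x) - p(x')|/s + (1 + |i - i'|)/y. $$
There are three kinds of pairs.

\emph{Equal or adjacent blocks.}
On the union~$T$ of two adjacent noncentral blocks, $u$ has Lipschitz constant~$O(1/(y|T|))$, and~$\ell_{m+1} \le |T| < \ell_m/100$.
By~\eqref{e:lipschitz} and~\eqref{e:brjuno}, the set~$T \times T$ contributes~$O(y^{-2})$.
There are~$O(y^2)$ such arcs~$T$.

\emph{Other pairs in one tile.}
By~\eqref{e:liouville}, two blocks of depths~$i, i'$ have $\cL$-measure~$O(e^{-|i-i'|})$.
Since~$\ell_m/s = 1/y$, each tile contributes~$O(1/y)$.

\emph{Other pairs in distinct tiles~$I, I'$.}
Let~$T$ be the shortest arc containing~$I \cup I'$.
The gap between the blocks has measure~$\asymp \omega(T)$, so their $\cL$-measure is~$O(e^{-i-i'}\omega(I)\omega(I')/\omega(T)^2)$.
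Summing over~$i$ and~$i'$, the two tiles contribute~$O\bigl( (|T|/s)^2 \omega(I)\omega(I')/\omega(T)^2 \bigr)$.
There is no gate in~$[n,m)$.
So for each dyadic~$h$ with~$\ell_m \lesssim h \lesssim s$, Lemma~\ref{l:real} shows that the pairs of tiles with~$|T| \asymp h$ contribute~$O((h/s)^2 \cdot s/h)$.
The sum over~$h$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:geometry}]
Let~$n$ be admissible.
Extend~$u$ to a function~$U$ on the sphere, harmonically outside~$Z$, and inside~$Z$ by
$$ \sum_{p \text{ tip}} \chi(|p|/s)\, \chi \bigl( \log(1 + |\nu - p|/\ell_{m+1})/y \bigr) \quad \text{or} \quad \chi(|\nu|/s) $$
in Case~I or~II, respectively.
The sum has~$O(y)$ nonzero terms, with disjoint supports and energy~$O(1/y)$ each.
Quasicircles are removable for continuous functions of finite energy, so by Lemma~\ref{l:energy} we have~$\int |\nabla U|^2 \lesssim 1$ on the sphere.

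Put~$N := \{U \le 1/4\}$, and let~$Y$ be the component of~$\{U \ge 3/4\}$ containing~$0$.
Each point of~$N$ is joined to~$\infty$ inside~$\{U \le 1/3\}$.
Indeed, by the minimum principle we may assume the point is in~$\overline{Z}$.
From there we move radially to the connected set~$\{U = 0\} \cap \overline{Z}$, go to the point~$1/2$ of~$\T$, and leave along the vertical ray over it, on which~$U \lesssim \rho_n(0)$.
Two continua that are close compared to their diameters have large relative capacity, so
$$ \dist(Y,N) \gtrsim \diam(Y). $$

The set~$N$ contains the point of~$\gamma$ of height~$C\rho_n(0)$.
In Case~II, the set~$Y$ contains the part of~$\gamma$ below height~$c\rho_n(0)$.
In Case~I, call a tile \emph{inner} if it is contained in~$[-s/4,s/4]$; the number of these is comparable to~$y$.
Let~$R$ be the rectangle of height~$c\rho_n(0)$ over the union of the inner tiles, with the half-disks~$|\zeta - g_I| < e^{-y/2}\omega(I)$ removed.
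We have~$u = 1$ wherever~$|x| \le s/2$ and~$\kappa_m(x) \le e^y$.
So by~\eqref{e:tile} and the Poisson formula, $1 - U \lesssim c + e^{-y/2}$ on~$R$.
Thus, for small~$c$ and large~$y_0$, the connected set~$R$ is contained in~$Y$, and it includes the part of~$\gamma$ below height~$c\rho_n(0)$.
In both cases we obtain~$\diam(Y) \gtrsim r_n \gtrsim \dist(Y,N)$, and therefore
\begin{equation}\label{e:Y}
\diam(Y) \asymp \dist(Y,N) \asymp r_n.
\end{equation}

\emph{Part 1.}
We have~$r_{n+1} \asymp r_n$ for all~$n$, so~\eqref{e:Y} gives~$r_{n+k} \le |e_{n+k}| \lesssim r_n$ for all~$n, k \ge 0$.
For each fixed~$c$, the set~$\{|z| \lesssim r_n,\ \dist(z,Z) \ge cr_n\}$ is covered by a bounded number of hyperbolic unit balls, so it contains a bounded number of the points~$e_{n+k}$.
The exponential decay follows.

\emph{Parts 2 and 4.}
It is enough to treat admissible~$n$.
The function~$\psi := \min\{1, \dist(\cdot,Y)/\dist(Y,N)\}$ is~$0$ on~$Y$ and~$1$ on~$N$.
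By~\eqref{e:Y}, for every measurable set~$X$,
$$ \area(X \cap B(0,Cr_n)) \gtrsim r_n^2 \int_X |\nabla\psi|^2. $$
In Case~II, $\psi$ goes from~$0$ to~$1$ across the half-annulus~$s \le |\nu| \le 2s$ in~$Z$, so its energy there is definite.
In Case~I, it does so across the half-annulus~$\ell_{m+1} \le |\nu - p| \le e^{2y}\ell_{m+1}$ at each endpoint~$p$ of an inner tile.
These half-annuli are disjoint, and each carries energy~$\gtrsim 1/y$.
This proves part~2.

In Case~I, by~\eqref{e:tile} the function~$u$ vanishes within distance~$ce^{-2y}\omega(I)$ of~$g_I$.
Reducing~$c$, we get
\begin{equation}\label{e:deep}
U \le 1/4 \quad \text{where} \quad |\zeta - g_I| \le ce^{-2y}\omega(I).
\end{equation}
So for each inner tile~$I$, the function~$\psi$ goes from~$0$ to~$1$ across~$S_I$, and has energy~$\gtrsim 1/y$ there.
This proves part~4.

\emph{Part 3.}
By part~1, unless~$n$ is bounded we can decrease it by~$O(1)$ so that it is admissible and~$|z| < \dist(Y,N)$.
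Then~$U(z) > 1/4$, and so~$|\zeta| \lesssim \rho_n(0)$.
If~$n$ is bounded, we replace it by~$0$ and this inequality is clear.
Decreasing~$n$ again by~$O(1)$, we may also assume~$|x(z)| \le \ell_n$ and~$k \ge n$.
It remains to bound~$d(z,e_n)$, which is at most~$\log(\rho_n(0)/\eta) + O(1)$.

If~$[n,k)$ contains exactly~$j$ gates, Lemma~\ref{l:real} gives
$$ \eta \ge \rho_k(x(z)) \gtrsim C^{-(k-n)} A^{-2j} \rho_n(0). $$
This suffices if~$j = 0$.
It also suffices if the last of these gates, say~$m$, satisfies~$m \ge n + L/2$, since then~$j \log A \lesssim M(m - n)$.
Otherwise~$m$ is the only gate in~$[n,k)$, and~$y \lesssim \varphi^{L/2} \le M$, so we are in Case~I.
Let~$I$ be the tile containing~$x(z)$.
By~\eqref{e:deep} and~\eqref{e:tile}, either~$\eta \gtrsim e^{-2y}\omega(I)$ or~$\kappa_m(x(z)) \lesssim e^{2y}$.
In both cases~$\eta \gtrsim C^{-(k-n)} e^{-4y} \rho_n(0)$, which completes the proof.
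\end{proof}

\section{Excursions}\label{s:excursions}
For a small absolute constant~$\eps > 0$, to be fixed in the proof of Lemma~\ref{l:entry}, put
$$ \Sigma := \{ z \in \Omega_0 : \eta \ge \eps|\xi| \} \quad \text{and} \quad E_n := \{ z \in \Sigma : \lev(z) = n \}. $$
The set~$\Sigma$ contains~$Z'$.
Each~$E_n$ lies at bounded hyperbolic distance from~$e_n$, so~$|z| \asymp \dist(z,Z) \asymp r_n$ on~$E_n$.
An \emph{excursion from~$n$ to~$n'$} is an orbit~$w, f(w), \ldots, f^k(w)$ with~$k \ge 1$, that starts in~$E_n$, ends in~$E_{n'}$, and avoids~$\Sigma$ in between.

\begin{prop}\label{p:excursion}
If an excursion from~$n$ to~$n'$ starts at~$w$, then~$\lev(-w) = n' + O(1)$.
In particular, $n' \ge n - O(1)$.
\end{prop}

We need two lemmas.
Let~$z$ be in~$\Omega_0 \setminus \Sigma$.
By Fact~\ref{f:angle}, the half-disk of radius~$c|\xi|$ centered at~$\xi$ is disjoint from~$\overline{Z'}$.
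So, in the external coordinate, $f$ extends by reflection to a univalent map on the whole disk.
It has bounded distortion on the concentric disk~$D_z$ of half the radius, which contains~$\zeta$.
Moreover, $f(z)$ is in~$\Omega_0$ by~\eqref{e:harmonic}.

\begin{lem}\label{l:symmetry}
For each~$z$ in~$\Omega' \cap \Omega_0$, at least one of~$z$ and~$-z$ is in~$\Sigma$.
\end{lem}

\begin{proof}
Let~$h$ be the harmonic measure of~$\partial Z'$ in~$\Omega' \cup \{\infty\}$.
By symmetry~$h(z) + h(-z) = 1$, while the half-disk above shows that~$h(z) \lesssim \eps$ if~$z \notin \Sigma$.
\end{proof}

\begin{lem}\label{l:entry}
If~$z$ is in~$\Omega_0$, and~$f^k(z)$ is the first point of its orbit in~$\Sigma$, then~$\lev(f^k(z)) = \lev(z) + O(1)$.
\end{lem}

\begin{proof}
Fix~$n$ and put~$H(w) := \eta(w)/\rho_n(x(w))$.
We first choose absolute constants~$\eps_0 > \eps_1 > 0$ such that, for small~$\eps$, the following properties hold.

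\begin{enumerate}
\item[(a)] Let~$H(w) \le \eps_0$, and let~$s \ge 0$ be least such that~$|x(w) + s\theta| \le 3\ell_n$.
Then for~$0 \le i \le s$ we have~$H(f^i(w)) \asymp H(w)$, and the foot of~$f^i(w)$ is within~$\ell_n$ of~$x(w) + i\theta$.
\item[(b)] If~$w \in \Omega_0 \setminus \Sigma$ and~$H(w) \ge \eps_0$, then~$H(f(w)) \ge \eps_1$.
\item[(c)] If~$w \in \Omega_0 \setminus \Sigma$ and~$H(w) \le \eps_1$, then~$H(f(w)) \le \eps_0$.
\end{enumerate}

Write~$x := x(w)$.
For~(a), take the branch of~$f^{-i}$ along~$(x - 3\ell_n, x + 3\ell_n)$.
By Lemma~\ref{l:real} and the Koebe theorems, it has bounded distortion on a definite neighborhood of~$[x + i\theta - \ell_n, x + i\theta + \ell_n]$, with derivative~$\asymp \rho_n(x)/\rho_n(x + i\theta)$.
Its image covers the disk of radius~$c\rho_n(x)$ centered at~$x$.
This gives~(a) for small~$\eps_0$.

For~(b), the arc~$[x - \ell_n, x + \ell_n]$ has measure at most~$\eta(w)/\eps_0$, so it lies in~$D_w$ if~$\eps$ is small compared to~$\eps_0$.
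Its image is then within~$C\eta(f(w))/\eps_0$ of the foot of~$f(w)$, in the coordinate~$\xi$.
So~\eqref{e:rho} gives~$H(f(w)) \gtrsim \eps_0$.

Property~(c) follows from~(a) when~$|x| > 3\ell_n$, after reducing~$\eps_1$.
When~$|x| \le 3\ell_n$, the real trace of~$D_w$ lies in an arc of length~$O(\ell_n)$ centered at~$0$, so bounded distortion on~$D_w$ gives~$H(f(w)) \lesssim \eps$.

Now fix~$\eps$ small compared to~$\eps_1$.
Suppose~$H(f^i(z))$ is in~$[\eps_1,\eps_0]$ for some~$i \le k$, and apply~(a) to~$f^i(z)$.
The point~$f^{i+s}(z)$ is in~$\Sigma$, so~$k \le i + s$, and therefore~$H(f^k(z)) \asymp 1$.
By~(b) and~(c), the sequence~$H(z), \ldots, H(f^k(z))$ cannot jump over~$[\eps_1,\eps_0]$.
So~$H(z) \ge 1$ implies~$H(f^k(z)) \gtrsim 1$, and~$H(z) < \eps_1$ implies~$H(f^k(z)) \lesssim 1$.
The lemma follows from~\eqref{e:rho}, by taking~$n = \lev(z)$ and then~$n = \lev(z) - C$.
\end{proof}

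\begin{proof}[Proof of Proposition~\ref{p:excursion}]
The second assertion follows from the first and part~3 of Proposition~\ref{p:geometry}.
If~$-w \notin \Sigma$, the first assertion is Lemma~\ref{l:entry} applied to~$-w$.

Suppose~$-w \in \Sigma$.
Since~$|-w| = |w|$, its level is~$n + O(1)$.
By Lemma~\ref{l:entry}, it is enough to show that~$\lev(f(w)) = n + O(1)$.
By~\eqref{e:rho}, every arc of length~$\ell_{n+k}$, and the complement of~$[-\ell_{n-k},\ell_{n-k}]$, have harmonic measure~$O(\lambda^k)$ at~$w$ and at~$-w$.
By~\eqref{e:harmonic}, their translates by~$\theta$ have harmonic measure~$O(\lambda^k)$ at~$f(w)$.
Take a large absolute~$k$.
The bound for short arcs gives~$\lev(f(w)) \le n + k$.
If~$n \ge k$, the other bound places the foot of~$f(w)$ in~$[\theta - \ell_{n-k}, \theta + \ell_{n-k}]$ and gives~$\eta(f(w)) \lesssim \rho_{n-k}(\theta)$.
So~$\lev(f(w)) \ge n - O(1)$.
\end{proof}

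We close this section with an area estimate.
By symmetry and part~2 of Proposition~\ref{p:geometry}, for suitable~$c$ and~$C$ the set
$$ O_n := Z' \cap \{ cr_n \le |z| \le Cr_n \} $$
has area~$\gtrsim r_n^2$.
It lies at bounded hyperbolic distance from~$e_n$, and each point belongs to a bounded number of the sets~$O_n$.
For~$X \subset \Omega_0$, let~$X^+$ be its hyperbolic neighborhood of a large absolute radius.
For each~$z$ in~$E_{n'}$ we claim that
\begin{equation}\label{e:holes}
\sum_{k \ge 0} \sum_{w \in X \cap f^{-k}(z)} |Df^k(w)|^{-2} \lesssim r_{n'}^{-2} \area \Bigl( X^+ \cap \bigcup_{k \ge 0} f^{-k}(O_{n'}) \Bigr).
\end{equation}
Indeed, continue all the inverse branches from~$z$ to a point~$z'$ of~$O_{n'}$ along a path of bounded length.
Derivatives change by bounded factors, and points of~$X$ stay in~$X^+$.
Now integrate over~$z'$, using that the sets~$f^{-k}(Z')$ are pairwise disjoint.

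\section{Convergence of the Poincar\'e series}\label{s:upper}
In this section there are only finitely many gates.
We prove the following proposition, and deduce part~1 of Theorem~\ref{t:reduced} from it in~\S\ref{ss:box}.

\begin{prop}\label{p:poincare}
There is an absolute constant~$c > 0$ such that, for~$t := 2 - c/M$,
$$ \sum_{n=0}^\infty r_n^t \sup_{z \in E_n} \cP(z,t) < \infty. $$
\end{prop}

\subsection{Exceptional excursions}
\begin{lem}\label{l:tail}
There is~$n_*$, depending on~$\theta$ and larger than every gate, such that for all~$n$ and~$k$,
$$ \area \{ z \in \Omega : |z| \lesssim r_n,\ \lev(z) \ge k \} \lesssim \lambda^{k - \max\{n,n_*\}} r_n^2. $$
Moreover, there is an absolute~$t_0 < 2$ such that for~$t_0 \le t \le 2$ and~$r > 0$,
$$ \int_{Z \cap B(0,r)} \dist(z,\partial Z)^{t-2} \, d\!\area \le C_\theta r^t. $$
\end{lem}

\begin{proof}
By Lemma~\ref{l:real}, adjacent arcs of equal and sufficiently small length have comparable measures.
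So the map~$\xi \mapsto x$ is quasisymmetric on short intervals, with an absolute constant.
Compose its Beurling--Ahlfors extension with the internal parametrization of~$Z$.
This extends~$\zeta \mapsto z$ to a neighborhood of~$\R$, as an orientation reversing map that is quasiconformal on small disks, with an absolute constant.

Consequently~$\partial Z$ is porous with an absolute constant, below a scale~$r_*$ that depends on~$\theta$.
So there is an absolute~$\beta > 0$ such that, for~$h \le r \le r_*$, the $h$-neighborhood of~$\partial Z$ meets each disk of radius~$r$ in area~$O((h/r)^\beta r^2)$.
This gives the second assertion.

By quasisymmetry, \eqref{e:rho}, and part~3 of Proposition~\ref{p:geometry}, there is~$n_1$ such that for~$n \ge n_1$ the points in the first assertion satisfy~$\dist(z,Z) \lesssim \lambda^{k-n} r_n$.
Taking~$n_1$ large, they then have area~$O(\lambda^{k-n} r_n^2)$.
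For~$n < n_1$, H\"older continuity gives~$\dist(z,Z) \le C_\theta \lambda^k$, and hence area at most~$C_\theta \lambda^k$.
It suffices to take~$n_* \ge n_1$ so large that~$C_\theta \lambda^{n_*} \le r_n^2$ for all~$n < n_1$.
\end{proof}

For an orbit~$w, \ldots, f^k(w)$ with both ends in~$\Sigma$, put~$\delta := \delta_k(w)$.
This is multiplicative under concatenation.
If the orbit goes from~$E_n$ to~$E_{n'}$, then
\begin{equation}\label{e:conversion}
\delta \asymp |Df^k(w)|^{-1} r_{n'}/r_n.
\end{equation}
To an excursion from~$n$ to~$n'$ we associate the integers
$$ j := (\min\{n',n_*\} - n)_+ \quad \text{and} \quad i := (n' - \max\{n,n_*\})_+. $$
By Proposition~\ref{p:excursion} we have~$|n' - n| \le i + j + O(1)$.

\begin{lem}\label{l:moment}
There are absolute constants~$\beta, C_1 > 0$ such that for all~$n, n'$ and each~$z$ in~$E_{n'}$, the sum of~$\delta^{2-\beta}$ over the excursions from~$E_n$ to~$z$ is at most~$e^{C_1 M(1+j)} \lambda^i$.
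\end{lem}

\begin{proof}
Apply~\eqref{e:holes} to the set~$X$ of the points~$-w$, where~$w$ starts one of these excursions.
Since~$|Df^k(-w)| = |Df^k(w)|$, Proposition~\ref{p:excursion}, Lemma~\ref{l:tail}, and~\eqref{e:conversion} give~$\sum \delta^2 \lesssim \lambda^i$.

By Lemma~\ref{l:symmetry}, there is a unique maximal backward orbit~$z_1, z_2, \ldots$ of~$z$ outside~$\Sigma$, possibly finite or empty.
With at most two exceptions, each excursion ending at~$z$ starts at some~$-z_k$, and then~$\delta \le \delta_1(z_1) \cdots \delta_1(z_{k-1})$.
Whenever~$-z_k$ is in~$E_n$, Proposition~\ref{p:excursion} and part~3 of Proposition~\ref{p:geometry} give
$$ d(z_k,Z') \le D := C(i + M(1+j)). $$
By~\eqref{e:contraction}, each such index~$k$ contributes a factor at most~$1 - ce^{-2D}$ to all the later products.
So~$\sum \delta \lesssim e^{2D}$.
The lemma follows from H\"older's inequality~$\sum \delta^{2-\beta} \le (\sum \delta^2)^{1-\beta} (\sum \delta)^\beta$, with~$\beta$ small.
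\end{proof}

Put~$C_2 := 2(C_1 + 1)/\beta$, and call an excursion \emph{exceptional} if
$$ \delta < e^{-C_2 M(1+j)}. $$
By Lemma~\ref{l:moment}, for~$0 \le \tau \le \beta/2$ the exceptional excursions from~$E_n$ to a given point of~$E_{n'}$ satisfy
\begin{equation}\label{e:exceptional}
\sum \delta^{2-\tau} \le e^{-M(1+j)} \lambda^i.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:poincare}]
For a nonnegative matrix indexed by pairs~$(n,n')$, let~$\|\cdot\|$ be the supremum over~$n$ of the sum over~$n'$.
Put
$$ \sG_t(n,n') := \sup_{z \in E_{n'}} \sum_{k \ge 0} \sum_{w \in E_n \cap f^{-k}(z)} \delta_k(w)^t. $$
By~\eqref{e:holes} with~$X = E_n$, and~\eqref{e:conversion}, there is an absolute constant~$C_3$ such that~$\|\sG_2\| \le C_3$.

Consider an orbit from~$\Sigma$ to~$\Sigma$, and split it into~$N$ excursions.
Along it, the quantity~$\min\{\lev,n_*\}$ stays in~$[0,n_*]$, and by Proposition~\ref{p:excursion} it decreases by at most~$C$ in each excursion.
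So the sum of the integers~$j$ of the excursions is at most~$CN + n_*$.
Given~$\sigma$ in~$(0,1)$, it follows that for~$\tau := c/M$, with~$c$ small in terms of~$\sigma$, the product of~$\delta^{-\tau}$ over the excursions that are not exceptional is at most~$C_\theta (1 + \sigma)^N$.
Give each excursion the weight
$$ W := \begin{cases} (1 + \sigma)\delta^{-\tau} & \text{if it is exceptional}; \\ 1 + \sigma & \text{otherwise}. \end{cases} $$
Then the whole orbit satisfies~$\delta^{2-\tau} \le C_\theta\, \delta^2 \prod W$.

Let~$\sK(n,n')$ be the supremum, over~$z$ in~$E_{n'}$, of the sum of~$\delta^2(W - 1)$ over the excursions from~$E_n$ to~$z$.
By~\eqref{e:exceptional} we have~$\|\sK\| \le \sigma C_3 + O(e^{-M})$.
For a small absolute~$\sigma$ and large~$L$, this is at most~$1/(2C_3)$.
As in Khas'minskii's lemma~\cite{Kha59}, expand~$\prod (1 + (W - 1))$ as a sum over subsets of the excursions.
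A subset with~$p$ elements cuts the orbit into~$p$ marked excursions and~$p + 1$ orbits from~$\Sigma$ to~$\Sigma$, possibly of length~$0$.
Hence, with~$t := 2 - \tau$,
$$ \|\sG_t\| \le C_\theta \sum_{p \ge 0} \|\sG_2 (\sK \sG_2)^p\| \le 2C_3 C_\theta. $$

Finally, let~$z$ be in~$E_{n'}$.
For~$k \ge 1$, the points of~$f^{-k}(z)$ come in pairs~$\pm w$ with the same~$|Df^k|$, and by Lemma~\ref{l:symmetry} each pair meets~$\Sigma$.
So~\eqref{e:conversion} gives~$r_{n'}^t \cP(z,t) \lesssim \sum_n r_n^t \sG_t(n,n')$.
Summing over~$n'$ gives the proposition, since~$r_n$ decays exponentially.
\end{proof}

\subsection{Proof of part 1 of Theorem~\ref{t:reduced}}\label{ss:box}
Let~$t$ be given by Proposition~\ref{p:poincare}.
For large~$L$ we have~$t \ge t_0$.
Put~$\Delta(z) := \dist(z,J)$.
Since~$J$ has zero area, it is enough to show that~$\Delta^{t-2}$ is integrable on~$B(0,3) \setminus J$.
Indeed, the $r$-neighborhood of~$J$ then has area at most~$C_\theta r^{2-t}$, so
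$$ \uBD(J) \le t = 2 - cL/\log A. $$

The integral over~$Z$ is finite by Lemma~\ref{l:tail}.
The rest of~$B(0,3) \setminus J$ is the union of the sets~$f^{-k}(X)$, for~$k \ge 0$, where
$$ X := Z' \cup \bigl( B(0,3) \setminus f^{-1}(B(0,3)) \bigr) \subset \Sigma. $$
For~$z$ in~$X$, all the inverse branches are univalent on~$B(z,\Delta(z))$.
So each~$w$ in~$f^{-k}(z)$ satisfies~$\Delta(w) \ge \Delta(z)|Df^k(w)|^{-1}/4$.
Changing variables, the integral over the union is at most
$$ C \int_X \Delta(z)^{t-2} \cP(z,t) \, d\!\area \le C \sum_n \sup_{E_n} \cP(\cdot,t) \int_{X \cap E_n} \Delta^{t-2} \, d\!\area. $$
The set~$X \setminus Z'$ is at positive distance from~$J$, and meets finitely many~$E_n$.
So by symmetry and Lemma~\ref{l:tail}, the last integral is at most~$C_\theta r_n^t$.
We conclude by Proposition~\ref{p:poincare}.
\qed

\section{Descent through the fjords}\label{s:lower}
In this section we prove part~2 of Theorem~\ref{t:reduced}, so there are gates~$m_0 < m_1 < \cdots$ with~$m_i = m_{i-1} + L + 1$.
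For each~$i \ge 1$, choose~$n_i$ in~$(m_{i-1},m_i)$ such that~$y := \ell_{n_i}/\ell_{m_i}$ is between~$(\log A)/100$ and~$(\log A)/10$.
Since~$\log A \asymp \varphi^L$, this is possible, and
$$ n_i = m_{i-1} + O(1). $$
Let~$B_i$ be the hyperbolic ball centered at~$e_{n_i}$ of a large absolute radius.
It is a topological disk, and it meets~$\partial Z' \subset J$.

\begin{prop}\label{p:descent}
Each~$B_i$ contains a family of pairwise disjoint pull-backs of~$B_{i+1}$ that cover a definite proportion of its area, and whose inverse branches contract the hyperbolic metric by a factor at most~$A^{-c}$.
\end{prop}

Fix~$i$, put~$n := n_i$ and~$m := m_i$, and let~$F$ be the set in part~4 of Proposition~\ref{p:geometry}.
Let~$z$ be in a sector~$S_I$ of~$F$, and write~$|\zeta - g_I| = R\,\omega(I)$, so that~$e^{-3y} \le R \le e^{-y/2}$.
By~\eqref{e:tile} and Lemma~\ref{l:real},
\begin{equation}\label{e:displacement}
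\rho_{m+1} \lesssim R^2 \omega(I) \quad \text{at the points of~$I$ within distance~$R\,\omega(I)$ of~$g_I$}.
\end{equation}
It follows that~$\lev(z) = m + 1$.
Also~$z \notin \Sigma$, because~$g_I$ is at distance~$\gtrsim \omega(I)$ from the tip~$0$.

\begin{lem}\label{l:small}
If~$z$ is in~$F$ and~$f^k(z)$ is in~$\Sigma$, then~$\delta_k(z) \lesssim e^{-y/2}$.
\end{lem}

\begin{proof}
Put~$q := q_{m+1}$, and let~$G$ be the branch of~$f^{-q}$ along the interior of~$I$.
It is univalent on the disk of radius~$c\,\omega(I)$ centered at~$g_I$.
By~\eqref{e:displacement}, it moves the two points~$g_I \pm R\,\omega(I)$ by~$O(R^2\omega(I))$.
So by the Koebe distortion theorem, within distance~$O(R\,\omega(I))$ of~$g_I$ we have
$$ |G' - 1| \lesssim R \quad \text{and} \quad |G - \operatorname{id}| \lesssim R^2\omega(I). $$
In particular, on a bounded hyperbolic neighborhood of~$z$, the map~$G$ moves points a hyperbolic distance~$O(R)$.

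Put~$\delta := \delta_k(z) \le 1$ and~$n' := \lev(f^k(z))$.
Pulling back~$O_{n'}$ along the orbit of~$z$, we obtain a subset~$O$ of~$f^{-k}(Z')$ of hyperbolic area~$\gtrsim \delta^2$, within hyperbolic distance~$C\delta$ of~$z$.
The sets~$G^j(O) \subset f^{-k-jq}(Z')$ are pairwise disjoint.
For~$0 \le j \le c\delta/R$, they have hyperbolic area~$\gtrsim \delta^2$ and lie within distance~$(C + 1)\delta$ of~$z$.
So~$\delta/R$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:descent}]
By part~4 of Proposition~\ref{p:geometry}, for suitable~$c$ and~$C$ the set
$$ F_0 := \{ z \in F \setminus J : cr_n \le |z| \le Cr_n \} $$
has area~$\gtrsim r_n^2$.
By Lemma~\ref{l:symmetry} we have~$-F_0 \subset \Sigma$, so~$-F_0$ lies at bounded hyperbolic distance from~$e_n$.

Each~$z$ in~$F_0$ either escapes or lands in~$Z'$, so its orbit enters~$\Sigma$; let~$k \ge 1$ be the first time it does.
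By Lemma~\ref{l:entry}, the point~$f^k(z) = f^k(-z)$ has level~$m + O(1)$, so it is at bounded hyperbolic distance from~$e_{n_{i+1}}$.
We choose the radius of the balls~$B_i$ to exceed the last two bounds by~$1$.
Since~$|Df^k(-z)| = |Df^k(z)|$ and~$\dist(z,Z) \lesssim \dist(-z,Z)$, Lemma~\ref{l:small} gives
$$ \delta := \delta_k(-z) \lesssim \delta_k(z) \lesssim A^{-1/200}. $$
The pull-back of~$B_{i+1}$ by~$f^k$ that contains~$-z$ lies between the hyperbolic balls of radii~$c\delta$ and~$C\delta$ centered at~$-z$.
So it is contained in~$B_i$.
These pull-backs cover~$-F_0$, and by the Vitali covering lemma a pairwise disjoint subfamily has area~$\gtrsim r_n^2$.
\end{proof}

\begin{proof}[Proof of part 2 of Theorem~\ref{t:reduced}]
Every inverse branch has bounded distortion on~$B_i$.
So, iterating Proposition~\ref{p:descent}, there is an absolute~$c_1 > 0$ with the following property.
For each~$N \ge 1$, the disk~$B_1$ contains pairwise disjoint pull-backs of~$B_{N+1}$, of diameter at most~$C_\theta A^{-cN}$, whose total area is at least~$c_1^N \area(B_1)$.
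Each of them meets~$J$.
Hence the neighborhood of~$J$ of radius~$C_\theta A^{-cN}$ has area at least~$c_1^N \area(B_1)$, and
$$ \lBD(J) \ge 2 - \frac{\log(1/c_1)}{c \log A}. $$
This completes the proof of Theorem~\ref{t:reduced}, and therefore that of Theorem~\ref{t:main}.
\end{proof}

\end{document}
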